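\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ess}{\mathrm{ess}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Smoothness of topological conjugacies]
{Smoothness of topological conjugacies for groups of toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

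\begin{abstract}
We consider a topological conjugacy $H$ between a group $\Gamma$ of toral automorphisms and a $C^\infty$ action of $\Gamma$. We prove that if $\Gamma$ is strongly irreducible, then $H$ is a $C^\infty$ diffeomorphism. The action need not be close to the linear one or have any hyperbolicity, and no regularity of $H$ is assumed. We obtain the same conclusion for Zariski dense groups acting on compact homogeneous spaces and for open sets of nonlinear actions. The main step is a general smoothness criterion for continuous equivariant maps.
\end{abstract}

\maketitle

\section{Introduction and global rigidity results}

Every matrix $A\in GL(d,\Z)$ acts on the torus $\T^d=\R^d/\Z^d$ as an automorphism. When $A$ has no eigenvalue of modulus one, the theorem of Franks and Manning provides, for every Anosov diffeomorphism $f$ homotopic to $A$, a homeomorphism $H$ with $A\circ H=H\circ f$. For most $f$ this conjugacy is only H\"older continuous. A large part of rigidity theory is devoted to finding conditions that force it to be smooth.

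For one automorphism, some hypothesis on $H$ or on the derivative of $f$ is unavoidable. Kalinin, Sadovskaya and Wang \cite{KSW1} proved that a weakly differentiable conjugacy is $C^\infty$ if $A$ is weakly irreducible and $f$ is a small perturbation of $A$. For $C^1$ conjugacies they later removed the smallness assumption \cite{KSW2}. Global results under assumptions on periodic data were recently obtained in \cite{KS,W}. The examples of de la Llave \cite{L} show that some irreducibility of $A$ is needed.

For a group of automorphisms one can hope that no hypothesis is needed at all. Let $\alpha$ and $\beta$ be $C^\infty$ actions of a group $\Gamma$ on closed manifolds $M$ and $N$. A map $H:M\to N$ is \emph{equivariant} if
\begin{equation}\label{conj}
\beta(\gamma)\circ H=H\circ\alpha(\gamma)\qquad\text{for all }\gamma\in\Gamma,
\end{equation}
and an equivariant homeomorphism is a \emph{conjugacy}. We call $\beta$ \emph{conjugacy rigid} if, for every $M$ and $\alpha$, every conjugacy is a $C^\infty$ diffeomorphism. In other words, the topological manifold $N$ has only one smooth structure in which all the maps $\beta(\gamma)$ are smooth.

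Earlier results in this direction restrict $\alpha$. If $\alpha$ has an Anosov element, smoothness of $H$ is known for higher rank abelian groups \cite{FKS,RHW} and for higher rank lattices \cite{BRHW}. These proofs use commuting elements, which many subgroups of $GL(d,\Z)$ do not have. Cawley \cite{Ca} treated Anosov actions of $SL(2,\Z)$ on $\T^2$. The work closest to ours is that of Gorodnik, Hitchman and Spatzier \cite{GHS}. They proved smoothness of conjugacies for Zariski dense subgroups of $SL(d,\Z)$, and of simple Lie groups acting on compact homogeneous spaces, provided that $\alpha$ is $C^1$ close to the algebraic action.
\vskip.1cm

In this paper we remove all restrictions on $\alpha$. Throughout, $\Gamma$ is finitely generated. A linear group is \emph{strongly irreducible} if it preserves no finite union of proper nonzero subspaces. For example, Zariski dense subgroups of $SL(d,\R)$ have this property.

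\begin{theorem}\label{tori}
Let $\Gamma$ be a subgroup of $GL(d,\Z)$, $d\ge2$, which is strongly irreducible on $\R^d$. Then any topological conjugacy between a $C^\infty$ action of $\Gamma$ on a closed manifold and the linear action on $\T^d$ is a $C^\infty$ diffeomorphism.
\end{theorem}

In particular, no smooth action on an exotic torus is topologically conjugate to such a linear action, although exotic tori can carry Anosov diffeomorphisms \cite{FJ}. For a single map we get the following criterion, in which $A$ may be reducible or non-hyperbolic and $f$ may be far from $A$.

\begin{corollary}
Let $H$ be a homeomorphism of $\T^d$ such that $A\circ H=H\circ f$, where $A\in GL(d,\Z)$, $d\ge 2$, and $f$ is a $C^\infty$ diffeomorphism. Suppose that $A$ and $B_1,\dots,B_k\in GL(d,\Z)$ generate a strongly irreducible group. Then $H$ is a $C^\infty$ diffeomorphism if and only if each $H^{-1}\circ B_i\circ H$ is one.
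\end{corollary}

The next theorem covers reducible groups and other homogeneous spaces. Let $G$ be a connected Lie group with Lie algebra $\g$ and let $\Lambda$ be a cocompact lattice in $G$. We consider two types of actions on $G/\Lambda$:
\begin{itemize}
\item[(a)] $\Gamma$ is a subgroup of $G$ acting by left translations;
\item[(b)] $G$ is simply connected and nilpotent, and $\Gamma$ is a group of automorphisms of the nilmanifold $G/\Lambda$.
\end{itemize}
In both cases $\Gamma$ acts linearly on $\g$.

\begin{theorem}\label{homog}
In case (a) or (b), suppose that the Zariski closure of the image of $\Gamma$ in $GL(\g)$ is semisimple without compact factors, and that no nonzero vector of $\g$ has a finite $\Gamma$-orbit. Then the action of $\Gamma$ on $G/\Lambda$ is conjugacy rigid.
\end{theorem}

This applies to every Zariski dense subgroup of a noncompact simple Lie group. The assumption on finite orbits cannot be omitted. Indeed, if a group of toral automorphisms with semisimple closure fixes a vector $v\neq0$, then it also preserves a nonzero integer linear form $\ell$. It then commutes with the homeomorphism $x\mapsto x+\varphi(\ell(x))\,v$ for every periodic function $\varphi$ with small Lipschitz constant.
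\vskip.1cm

Both theorems are cases of a result that involves no algebraic structure. Let $\mu$ be a finitely supported probability measure whose support generates $\Gamma$, and let $\mu^n$ be its $n$-th convolution power. An action $\beta$ is \emph{expanding on average} if for some $n$
$$
\int \log\|D\beta(\gamma)v\|\,d\mu^n(\gamma)>0\qquad\text{for all unit vectors }v\in TN.
$$
It is \emph{coexpanding on average} if the same holds for the induced action on $T^*N$. It is \emph{stiff} if every $\mu$-stationary probability measure on $N$ is $\Gamma$-invariant. The measure $\mu$ is \emph{symmetric} if $\mu(\gamma^{-1})=\mu(\gamma)$ for all $\gamma$.

\begin{theorem}\label{stiff}
If a $C^\infty$ action on a closed manifold is stiff, expanding on average, and coexpanding on average for some symmetric $\mu$, then it is conjugacy rigid.
\end{theorem}

Combining this with measure rigidity on surfaces \cite{BRH,Ch}, we obtain the following.

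\begin{corollary}\label{surfaces}
An area preserving $C^\infty$ action on a closed connected surface which is expanding on average for some symmetric $\mu$ is conjugacy rigid.
\end{corollary}

When both actions expand, neither stiffness nor symmetry is needed. Closeness of actions below refers to a fixed finite set of generators.

\begin{theorem}\label{pairs}
Let $\alpha_0$ and $\beta_0$ be volume preserving $C^\infty$ actions on closed manifolds $M$ and $N$, both expanding and coexpanding on average for the same $\mu$. Let $\alpha$ and $\beta$ be $C^\infty$ actions sufficiently $C^1$ close to $\alpha_0$ and $\beta_0$. Then every continuous equivariant map from $\alpha$ to $\beta$ is $C^\infty$, and every conjugacy between them is a $C^\infty$ diffeomorphism.
\end{theorem}

Thus, near any of the algebraic actions above, the topological and smooth classifications coincide, also for pairs of nonlinear actions.
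\vskip.1cm

We now outline the proofs. As in \cite{KSW1}, we treat \eqref{conj} as a twisted cohomological equation and do not establish regularity along invariant foliations, which in our setting need not exist. Consider an oscillation of $H$ near $x$ with frequency $\xi\in T_x^*M$ and amplitude $v\in T_{H(x)}N$. Equation \eqref{conj} reproduces it near $\alpha(\gamma)x$, with the frequency moved by $\alpha$ and the amplitude moved by $\beta$. If typical $\gamma$ increase the amplitude without decreasing the frequency, then such oscillations must be negligible. To make this precise we average the equations \eqref{conj} with matrix weights depending on $(x,\xi)$, and obtain an operator which contracts high frequencies in a Sobolev space of any prescribed order.

The use of pseudodifferential calculus together with coexpansion is due to DeWitt and Dolgopyat \cite{DD}, who proved an essential spectral gap for the Markov operator on Sobolev spaces of small order. Here the adapted weights are what gives access to all orders. We handle the nonlinearity of $\beta$ by Meyer's linearization \cite{Me}.

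In Theorem \ref{stiff} nothing is assumed about the derivative of $\alpha$. However, stiffness is a topological invariant, and we show that a stiff action cannot contract covectors on average. For the algebraic actions, stiffness is a deep theorem of Benoist and Quint \cite{BQ1,BQ2}. Finally, the inverse of a smooth homeomorphism has bounded variation. This is enough regularity to run the argument a second time, for $H^{-1}$.
\vskip.1cm

In Section \ref{statements} we state two general results, Theorems \ref{regularity} and \ref{noncontraction}. Section \ref{facts} collects the facts that we quote. In Section \ref{linearized} we linearize the conjugacy equation. Theorems \ref{regularity} and \ref{noncontraction} are proved in Sections \ref{proof reg} and \ref{proof non}, and the results of this section are deduced in Section \ref{proof main}.

\section{Results on regularity of equivariant maps}\label{statements}

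Let $\alpha$ be a $C^\infty$ action of $\Gamma$ on a closed Riemannian manifold $M$. We write $\gamma x$ for $\alpha(\gamma)x$. Let $E$ be a continuous Euclidean vector bundle over $M$ on which $\Gamma$ acts by continuous bundle automorphisms covering $\alpha$. We set
\begin{equation}\label{exponent}
\ell_n(E)=\min_{e\in E,\ |e|=1}\int\log|\gamma e|\,d\mu^n(\gamma),
\qquad
\lambda(E)=\lim_{n\to\infty}\frac{\ell_n(E)}n=\sup_{n\ge 1}\frac{\ell_n(E)}n .
\end{equation}
The limit exists and equals the supremum because $\ell_{n+k}\ge \ell_n+\ell_k$. It does not depend on the metric. We will use three such bundles and denote
$$
\lambda(\alpha)=\lambda(TM),\qquad \lambda^*(\alpha)=\lambda(T^*M),\qquad \lambda^J(\alpha)=\lambda(\det TM).
$$
Here $\gamma$ sends $\xi\in T_x^*M$ to $\gamma\xi=\xi\circ (D_x\alpha(\gamma))^{-1}\in T^*_{\gamma x}M$. It multiplies lengths in $\det TM$ by the Jacobian $J_\gamma(x)=|\det D_x\alpha(\gamma)|$. Expansion and coexpansion on average mean that $\lambda(\alpha)>0$ and $\lambda^*(\alpha)>0$, respectively. If $\alpha$ preserves a volume, then $\lambda^J(\alpha)=0$.

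We denote by $W^t$ the $L^2$ Sobolev space of order $t$. A map $H:M\to N$ is in $W^t$ if its composition with a smooth embedding $N\subset\R^m$ is in $W^t$.

\begin{theorem}\label{regularity}
Let $\alpha$ and $\beta$ be $C^\infty$ actions of $\Gamma$ on closed manifolds $M$ and $N$, and let
$$
q(t)=2\lambda(\beta)+2t\,\lambda^*(\alpha)+\lambda^J(\alpha).
$$
Let $H:M\to N$ be a continuous equivariant map which is in $W^{t_0}$ for some $t_0>0$. If $q>0$ on an interval $[t_0,s]$, then $H\in W^s$. In particular, if $q(t_0)>0$ and $\lambda^*(\alpha)\ge0$, then $H$ is $C^\infty$.
\end{theorem}

If $\beta$ is expanding on average, then the initial regularity is automatic, see Lemma \ref{holder}. This gives the following criterion, in which $H$ need not be invertible.

\begin{corollary}\label{criterion}
If $\lambda(\beta)>0$, $\lambda^*(\alpha)\ge0$, and $2\lambda(\beta)+\lambda^J(\alpha)>0$, then every continuous equivariant map $M\to N$ is $C^\infty$.
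\end{corollary}

The next theorem provides the required inequalities for $\alpha$ from topological information alone.

\begin{theorem}\label{noncontraction}
If $\mu$ is symmetric and $\alpha$ is stiff, then $\lambda(E)\ge0$ for every bundle $E$ as above. In particular, $\lambda(\alpha)$, $\lambda^*(\alpha)$, and $\lambda^J(\alpha)$ are nonnegative.
\end{theorem}

\begin{remark}
These results give no information for abelian groups of toral automorphisms, for which $\lambda(\beta)\le0$. For cyclic groups this is unavoidable by structural stability.
\end{remark}

\section{Basic notations and facts}\label{facts}

\subsection{Sobolev spaces and pseudodifferential operators}
Let $\Delta_M\ge0$ be the Laplacian of $M$ and let $\D^t=(1+\Delta_M)^{t/2}$. We equip $W^t=W^t(M,\C^m)$ with the norm $\|w\|_t=\|\D^tw\|_{L^2}$. For a bounded operator, $\|\cdot\|_{\ess}$ denotes its distance to the compact operators.

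All our pseudodifferential operators are classical, with matrix symbols. We identify a principal symbol with its restriction to the unit cotangent bundle $S^*M$. We use the following standard facts, see \cite[Section 18.1]{Ho} and \cite{Sh}.
\begin{itemize}
\item[(P1)] Every smooth matrix function on $S^*M$ is the principal symbol of an operator of order $0$, and such operators are bounded on all $W^t$. Principal symbols multiply under composition. The operator $\D^t$ has order $t$ and principal symbol $|\xi|^t$.
\item[(P2)] Let $f$ be a diffeomorphism and let $f^*w=w\circ f$. If $P$ has principal symbol $\sigma$, then $f^*P(f^*)^{-1}$ is a pseudodifferential operator of the same order with principal symbol $\sigma(fx,\xi\circ(D_xf)^{-1})$.
\item[(P3)] If $P$ has order $0$ and principal symbol $\sigma$, which may be a rectangular matrix, then $\|P\|_{\ess}\le\max_{S^*M}\|\sigma\|$ on $L^2$. By (P1), the same bound holds on every $W^t$.
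\end{itemize}

\begin{lemma}\label{neumann}
Let $t<t'$, and let $\cR$ be a linear operator which is bounded, with $\|\cR\|_{\ess}<1$, on both $W^t$ and $W^{t'}$. If $u\in W^t$ and $u-\cR u\in W^{t'}$, then $u\in W^{t'}$.
\end{lemma}

\begin{proof}
Let $P_r$ be the spectral projection of $\Delta_M$ corresponding to $(r,\infty)$. In both spaces it is an orthogonal projection which tends strongly to $0$ as $r\to\infty$. Hence $\|\mathcal K P_r\|\to0$ for every compact $\mathcal K$, and so $\|\cR P_r\|<1$ on both spaces for large $r$. Since $(1-P_r)u$ is smooth,
$$
\psi=(1-\cR P_r)u=(u-\cR u)+\cR(1-P_r)u\in W^{t'}.
$$
The series $u=\sum_{k\ge0}(\cR P_r)^k\psi$ converges in $W^t$, and also in $W^{t'}$.
\end{proof}

\subsection{Random walks}
Recall that $\mu$ is finitely supported and that its support generates $\Gamma$. A probability measure $\nu$ is \emph{stationary} if $\nu=\sum_\gamma\mu(\gamma)\,\gamma_*\nu$. Stationary measures decompose into ergodic ones, so it suffices to check stiffness for the latter.

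\begin{theorem}[Furstenberg \cite{Fu}, see also {\cite[Chapter 4]{BQ3}}]\label{furst}
Suppose that $\Gamma$ acts on a finite dimensional Euclidean space by linear maps of determinant $\pm1$, and that its image is unbounded and strongly irreducible. Then $\frac1n\int\log|\gamma v|\,d\mu^n(\gamma)$ converges to a positive constant, uniformly over unit vectors $v$.
\end{theorem}

\begin{theorem}\label{BQ}
In each of the following cases, every ergodic stationary probability measure is $\Gamma$-invariant.
\begin{itemize}
\item[(i)] {\em (Benoist--Quint \cite{BQ1})} $\Gamma$ is a strongly irreducible subgroup of $SL(d,\Z)$, $d\ge2$, acting on $\T^d$.
\item[(ii)] {\em (Benoist--Quint \cite{BQ2})} $\Gamma$ is a subgroup of a real Lie group $G$ acting on the quotient of $G$ by a lattice, and the Zariski closure of $\Ad\Gamma$ is Zariski connected and semisimple without compact factors.
\item[(iii)] {\em (Brown--Rodriguez Hertz \cite{BRH}, Chung \cite{Ch})} $\Gamma$ acts on a closed connected surface by area preserving $C^\infty$ diffeomorphisms, and the action is expanding on average.
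\end{itemize}
\end{theorem}

\section{Linearized conjugacy equation}\label{linearized}

In this section we show that, at high frequencies, the composition $F\circ u$ with a continuous map $u$ is a small perturbation of a linear expression in $u$ with smooth coefficients. The argument is Meyer's \cite{Me}. We include it because we need the same error operator to be small on two Sobolev spaces.

We fix a Schwartz function $\chi$ on $\R^d$ whose Fourier transform has compact support and equals $1$ near $0$. For $j\ge0$ let $S_j$ be the convolution with $2^{jd}\chi(2^j\cdot)$, and let $\Delta_j=S_{j+1}-S_j$. Then $\|w\|_t^2$ is comparable to $\|S_0w\|_{L^2}^2+\sum_j 2^{2jt}\|\Delta_jw\|_{L^2}^2$.

\begin{lemma}\label{meyer}
Let $0<t<k$, where $k\in\N$. Let $g_j$ be smooth matrix functions on $\R^d$ with $\|\partial^\kappa g_j\|_\infty\le\delta\, 2^{j|\kappa|}$ for all $|\kappa|\le k$. Then
$$
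\Big\|\sum_j g_j\,\Delta_jw\Big\|_t\le C\delta\,\|w\|_t,
$$
where $C$ does not depend on $\delta$, $g_j$, or $w$.
\end{lemma}

\begin{proof}
For $|\kappa|\le k$ the Leibniz rule gives $\|\partial^\kappa(g_j\Delta_jw)\|_{L^2}\le C\delta\,2^{j|\kappa|}\|\Delta_jw\|_{L^2}$. Using this with $|\kappa|=0$ and with $|\kappa|=k$, we obtain
$$
2^{lt}\,\|\Delta_l(g_j\Delta_jw)\|_{L^2}\le C\delta\,\min\{2^{(l-j)t},\,2^{(j-l)(k-t)}\}\cdot 2^{jt}\,\|\Delta_jw\|_{L^2}.
$$
The same bound with $l=0$ holds for $S_0$ in place of $\Delta_l$. The minimum is summable over $l-j\in\Z$, so the lemma follows from Young's inequality for sequences.
\end{proof}

\begin{proposition}\label{linearization}
Let $0<t<t'$, let $u:M\to\R^m$ be a continuous map in $W^t$, and let $F\in C_c^\infty(\R^m,\R^m)$. For every $\delta>0$ there exist a smooth matrix function $\tilde a$ on $M$ and a linear operator $\mathcal E$ such that
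$$
F\circ u-\tilde a\,u-\mathcal Eu\in C^\infty,\qquad \|\tilde a-DF\circ u\|_\infty\le\delta,
$$
and the norm of $\mathcal E$ is at most $\delta$ on both $W^t$ and $W^{t'}$.
\end{proposition}

\begin{proof}
First we consider a compactly supported continuous map $U:\R^d\to\R^m$ in $W^t$. Since $S_jU\to U$ uniformly, for every $j_0$ we have a uniformly convergent telescoping series
\begin{equation}\label{telescope}
\begin{gathered}
F(U)=F(S_{j_0}U)+\sum_{j\ge j_0}h_j\,\Delta_jU,\\
\text{where}\quad h_j=\int_0^1DF(S_jU+r\Delta_jU)\,dr .
\end{gathered}
\end{equation}
As $j\to\infty$, the functions $h_j$ tend to $DF(U)$ uniformly. For $\kappa\ne0$, uniform continuity of $U$ gives
$$
\partial^\kappa S_jU(x)=2^{j|\kappa|}\int\partial^\kappa\chi(y)\,\big(U(x-2^{-j}y)-U(x)\big)\,dy=o(2^{j|\kappa|})
$$
uniformly in $x$. Hence $\|\partial^\kappa h_j\|_\infty=o(2^{j|\kappa|})$ by the chain rule.

We fix an integer $k>t'$ and a number $\delta'>0$. We choose a smooth matrix function $a$, with all derivatives bounded, such that $\|a-DF(U)\|_\infty\le\delta'$. If $j_0$ is large, then
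$$
\|\partial^\kappa(h_j-a)\|_\infty\le2\delta'\,2^{j|\kappa|}\qquad\text{for all }j\ge j_0\text{ and }|\kappa|\le k.
$$
By Lemma \ref{meyer}, the operator $\mathcal E'w=\sum_{j\ge j_0}(h_j-a)\Delta_jw$ has norm at most $C\delta'$ on $W^t$ and on $W^{t'}$. By \eqref{telescope},
$$
F(U)-aU-\mathcal E'U=F(S_{j_0}U)-a\,S_{j_0}U\in C^\infty .
$$

Now let $\{\varphi_i\}$ be a finite smooth partition of unity on $M$ subordinate to coordinate charts. Let $\psi_i$ be a smooth cutoff supported in the $i$-th chart and equal to $1$ on $\supp\varphi_i$. Applying the above to $U_i=\psi_iu$, we obtain $a_i$ and $\mathcal E_i'$. Since $U_i=u$ on $\supp\varphi_i$, the function and the operator
$$
\tilde a=\sum_i\varphi_i\,a_i\qquad\text{and}\qquad \mathcal Ew=\sum_i\varphi_i\,\mathcal E_i'(\psi_iw)
$$
have the required properties when $\delta'$ is small enough.
\end{proof}

\section{Proof of Theorem \ref{regularity}}\label{proof reg}

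We embed $N$ in $\R^m$, give it the induced metric, and write $u:M\to\R^m$ for the map $H$. We denote $f_\gamma=\alpha(\gamma)$.

\subsection{The averaged inequality}
Since $q(t_0)>0$ and $q(s)>0$, there is $n$ such that
$$
2\,\ell_n(TN)+2t\,\ell_n(T^*M)+\ell_n(\det TM)\ge\log16
$$
for $t=t_0$ and $t=s$, and hence for all $t\in[t_0,s]$. We fix this $n$ and put $p_\gamma=\mu^n(\gamma)$. All sums over $\gamma$ below run over the finite set where $p_\gamma>0$. By Jensen's inequality,
\begin{equation}\label{jensen}
\sum_\gamma p_\gamma\,|\gamma\xi|^{2t}\,J_\gamma(x)\,|D\beta(\gamma)v|^2\ge16\,|v|^2
\end{equation}
for all $t\in[t_0,s]$, $(x,\xi)\in S^*M$, and $v\in TN$. We also fix $\eta>0$ so small that
\begin{equation}\label{eta}
|\gamma\xi|^{-2\eta}\le2\qquad\text{for all these $\gamma$ and all }(x,\xi)\in S^*M.
\end{equation}
Since $\eta$ does not depend on $t$, the theorem follows from finitely many applications of the next proposition and the Sobolev embedding theorem.

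\begin{proposition}\label{step}
If $t\in[t_0,s]$ and $u\in W^t$, then $u\in W^{t+\eta}$.
\end{proposition}

We prove it in the rest of this section. From now on $t$ is fixed, and $\tau$ stands for either of the numbers $t$ and $t+\eta$.

\subsection{Construction of the weights}
We choose $\pi\in C_c^\infty(\R^m,\R^m)$ which coincides near $N$ with the nearest point projection to $N$. We also choose $F_\gamma\in C_c^\infty(\R^m,\R^m)$ which coincide near $N$ with $\beta(\gamma)\circ\pi$. Then
\begin{equation}\label{equations}
u=\pi\circ u\qquad\text{and}\qquad u\circ f_\gamma=F_\gamma\circ u .
\end{equation}
The matrix $\Pi(x)=D\pi(u(x))$ is the orthogonal projection onto $T_{u(x)}N$, and
$$
a_\gamma(x):=DF_\gamma(u(x))=D\beta(\gamma)\,\Pi(x).
$$
Both depend continuously on $x$. For $(x,\xi)\in S^*M$ we define
$$
\omega_\gamma(x,\xi)=|\gamma\xi|^{2t}J_\gamma(x)
\qquad\text{and}\qquad
\Sigma(x,\xi)=\sum_\gamma p_\gamma\,\omega_\gamma\,a_\gamma^T a_\gamma .
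$$
The symmetric matrix $\Sigma$ vanishes on the normal space to $N$ at $u(x)$ and preserves the tangent space. On the latter, $\Sigma\ge16$ by \eqref{jensen}. Therefore $\Sigma^+=(\Sigma+1-\Pi)^{-1}\Pi$ is a continuous symmetric matrix function with
$$
\Sigma^+\Sigma=\Pi,\qquad \Sigma^+\Sigma\,\Sigma^+=\Sigma^+,\qquad \|\Sigma^+\|\le1/16 .
$$
We set $b_\gamma=\omega_\gamma\,\Sigma^+a_\gamma^T$. Then
$$
\sum_\gamma p_\gamma\, b_\gamma a_\gamma=\Pi .
$$
By \eqref{eta} we have $\omega_\gamma\,|\gamma\xi|^{-2\tau}J_\gamma^{-1}=|\gamma\xi|^{2(t-\tau)}\le2$. Hence, in the sense of quadratic forms,
$$
\sum_\gamma p_\gamma\,|\gamma\xi|^{-2\tau}J_\gamma^{-1}\,b_\gamma b_\gamma^T\;\le\;2\,\Sigma^+\Sigma\,\Sigma^+\;\le\;1/8 .
$$
Approximating $b_\gamma$ uniformly, we find smooth real matrix functions $\tilde b_\gamma$ on $S^*M$ such that, for both values of $\tau$,
\begin{equation}\label{weights}
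\Big\|\Pi-\sum_\gamma p_\gamma\,\tilde b_\gamma a_\gamma\Big\|\le\frac18
\quad\text{and}\quad
\Big\|\sum_\gamma p_\gamma\,|\gamma\xi|^{-2\tau}J_\gamma^{-1}\,\tilde b_\gamma\tilde b_\gamma^T\Big\|\le\frac14 .
\end{equation}
We fix pseudodifferential operators $B_\gamma$ of order $0$ with principal symbols $\tilde b_\gamma$, and define
$$
\cT w=\sum_\gamma p_\gamma\,B_\gamma(w\circ f_\gamma).
$$

\begin{lemma}\label{essential}
The operator $\cT$ satisfies $\|\cT\|_{\ess}\le1/2$ on both $W^t$ and $W^{t+\eta}$.
\end{lemma}

\begin{proof}
We need to estimate $\D^\tau\cT\D^{-\tau}$ on $L^2$. The operators $U_\gamma w=J_\gamma^{1/2}\,(w\circ f_\gamma)$ are unitary on $L^2$, and
$$
\D^\tau B_\gamma f_\gamma^*\,\D^{-\tau}=C_\gamma U_\gamma,\qquad\text{where}\quad
C_\gamma=\D^\tau B_\gamma\,\big(f_\gamma^*\D^{-\tau}(f_\gamma^*)^{-1}\big)\,J_\gamma^{-1/2}.
$$
By (P1) and (P2), $C_\gamma$ is a pseudodifferential operator of order $0$ with principal symbol $c_\gamma=|\gamma\xi|^{-\tau}J_\gamma^{-1/2}\,\tilde b_\gamma$.

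Thus $\D^\tau\cT\D^{-\tau}$ is the composition of the maps
$$
w\mapsto(\sqrt{p_\gamma}\,U_\gamma w)_\gamma\qquad\text{and}\qquad (w_\gamma)_\gamma\mapsto\sum_\gamma\sqrt{p_\gamma}\,C_\gamma w_\gamma .
$$
The first map is an isometry from $L^2$ into $\bigoplus_\gamma L^2$. The second is a pseudodifferential operator of order $0$ whose principal symbol is the block row $(\sqrt{p_\gamma}\,c_\gamma)_\gamma$. The norm of this row is $\|\sum_\gamma p_\gamma c_\gamma c_\gamma^T\|^{1/2}$, which is at most $1/2$ by \eqref{weights}. The lemma follows from (P3).
\end{proof}

\subsection{Completing the proof of Proposition \ref{step}}
Let $\delta>0$. We apply Proposition \ref{linearization} with $t'=t+\eta$ to the maps $\pi$ and $F_\gamma$. Equations \eqref{equations} then give, modulo $C^\infty$ functions,
$$
u\equiv\tilde\Pi u+\mathcal E_0u\qquad\text{and}\qquad u\circ f_\gamma\equiv\tilde a_\gamma u+\mathcal E_\gamma u .
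$$
Here $\tilde\Pi$ and $\tilde a_\gamma$ are smooth and uniformly $\delta$-close to $\Pi$ and $a_\gamma$. The operators $\mathcal E_0$ and $\mathcal E_\gamma$ have norm at most $\delta$ on both spaces $W^\tau$.

We apply $p_\gamma B_\gamma$ to the second relation, sum over $\gamma$, and subtract the result from the first relation. This yields $u-\cR u\in C^\infty$, where $\cR=\cT+Q+\mathcal E$,
$$
Q=\tilde\Pi-\sum_\gamma p_\gamma B_\gamma\,\tilde a_\gamma,\qquad\text{and}\qquad
\mathcal E=\mathcal E_0-\sum_\gamma p_\gamma B_\gamma\,\mathcal E_\gamma .
$$
The operators $B_\gamma$ were chosen before $\delta$. Hence there is a constant $C$, independent of $\delta$, such that on both spaces $\|\mathcal E\|\le C\delta$ and, by \eqref{weights} and (P3), $\|Q\|_{\ess}\le 1/8+C\delta$. Together with Lemma \ref{essential} this gives
$$
\|\cR\|_{\ess}\le 1/2+1/8+2C\delta<1
$$
on $W^t$ and on $W^{t+\eta}$ for small $\delta$. Now Lemma \ref{neumann} shows that $u\in W^{t+\eta}$. This proves Proposition \ref{step} and Theorem \ref{regularity}. \qed

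\section{Proof of Theorem \ref{noncontraction}}\label{proof non}

Following Furstenberg and Kifer \cite{FK}, we realize $\lambda(E)$ by a stationary measure on the projective bundle $\mathbb PE$, and pass to the subbundle that this measure spans. We then compute the determinant on this subbundle in two ways.

We define a continuous function on the compact space $\mathbb PE$ by
$$
\phi([e])=\int\log\frac{|\gamma e|}{|e|}\,d\mu(\gamma).
$$
Let $e_n$ attain the minimum in \eqref{exponent}, and let $\hat\nu_n=\frac1n\sum_{k=0}^{n-1}\mu^k*\delta_{[e_n]}$. Then $\int\phi\,d\hat\nu_n=\ell_n(E)/n$. Any weak limit point of $\hat\nu_n$ is a stationary measure for which the integral of $\phi$ equals $\lambda(E)$. Passing to an ergodic component, we obtain an ergodic stationary measure $\hat\nu$ on $\mathbb PE$ with
$$
\lambda':=\int\phi\,d\hat\nu\le\lambda(E).
$$
It remains to show that $\lambda'\ge0$.

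Let $\gamma_1,\gamma_2,\dots$ be independent random elements with distribution $\mu$. By the Birkhoff ergodic theorem, for $\hat\nu$-almost every $[e]$ we have
\begin{equation}\label{birkhoff}
\lim_{n\to\infty}\frac1n\log|\gamma_n\cdots\gamma_1e|=\lambda'\qquad\text{almost surely.}
\end{equation}

The projection $\nu$ of $\hat\nu$ to $M$ is ergodic and stationary, and hence it is invariant by stiffness. Let $\hat\nu_x$ be the conditional measures of $\hat\nu$ on the fibers, and let $V_x\subset E_x$ be the linear span of $\supp\hat\nu_x$. Stationarity of $\hat\nu$ and invariance of $\nu$ give
$$
\hat\nu_x=\sum_\gamma\mu(\gamma)\,\gamma_*\hat\nu_{\gamma^{-1}x}\qquad\text{for $\nu$-almost every }x.
$$
Hence $\gamma V_x\subset V_{\gamma x}$ almost everywhere for each $\gamma\in\supp\mu$. Since $\mu$ is symmetric, equality holds. By ergodicity, $\dim V_x$ is almost everywhere equal to a constant $k\ge1$.

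We consider the additive cocycle
$$
\rho(\gamma,x)=\log\big|\det(\gamma:V_x\to V_{\gamma x})\big|,
$$
which is measurable and bounded for each $\gamma$. We have $\rho(\gamma^{-1},\gamma x)=-\rho(\gamma,x)$. Since $\nu$ is invariant and $\mu$ is symmetric, it follows that $\iint\rho\,d\mu\,d\nu=0$. So for almost every $x$
\begin{equation}\label{det zero}
\lim_{n\to\infty}\frac1n\,\rho(\gamma_n\cdots\gamma_1,x)=0\qquad\text{almost surely.}
\end{equation}

On the other hand, for almost every $x$ the lines satisfying \eqref{birkhoff} have full $\hat\nu_x$-measure. Hence we can choose a basis $e_1,\dots,e_k$ of $V_x$ consisting of vectors that satisfy \eqref{birkhoff}. By Hadamard's inequality,
$$
\rho(\gamma_n\cdots\gamma_1,x)\le\sum_{i=1}^k\log|\gamma_n\cdots\gamma_1e_i|-\log|e_1\wedge\dots\wedge e_k| .
$$
Dividing by $n$ and using \eqref{birkhoff} and \eqref{det zero}, we conclude that $0\le k\lambda'$. \qed

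\section{Proofs of the rigidity results}\label{proof main}

To apply Theorem \ref{regularity} we need some positive Sobolev regularity. We obtain it for $H$ and for $H^{-1}$ in two different ways.

\subsection{H\"older continuity of $H$}

\begin{lemma}\label{holder}
If $\lambda(\beta)>0$, then every continuous equivariant map $H:M\to N$ is H\"older continuous.
\end{lemma}

\begin{proof}
We choose $n$ with $\ell_n(TN)\ge\log4$ and put $\Phi=\supp\mu^n$. For each $v\in TN$ there is $\gamma\in\Phi$ with $|D\beta(\gamma)v|\ge4|v|$. Since $\Phi$ is finite and $N$ is compact, there is $r_0>0$ with the following property. Whenever $d(y,y')<r_0$, some $\gamma\in\Phi$ satisfies
$$
d(\beta(\gamma)y,\,\beta(\gamma)y')\ge2\,d(y,y').
$$

Let $L>2$ be a common Lipschitz constant for the maps $\alpha(\gamma)$, $\gamma\in\Phi$, and let
$$
\theta(r)=\sup\,\{d(H(x),H(x')):\ d(x,x')\le r\}.
$$
By continuity of $H$, there is $r_1>0$ such that $\theta(r)<r_0$ for $r\le r_1$. For such $r$, equation \eqref{conj} gives $2\theta(r)\le\theta(Lr)$. Iterating this, we obtain $\theta(r)\le Cr^{\log2/\log L}$.
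\end{proof}

A H\"older continuous map is in $W^{t_0}$ for all small $t_0>0$. Hence Corollary \ref{criterion} follows from Lemma \ref{holder} and Theorem \ref{regularity}.

\subsection{Sobolev regularity of $H^{-1}$}
The following lemma is an elementary case of known results on inverses of Sobolev homeomorphisms, compare \cite{HKO}.

\begin{lemma}\label{BV}
If a homeomorphism $H:M\to N$ between closed manifolds is a $C^\infty$ map, then $K=H^{-1}$ is in $W^t$ for every $t<1/2$.
\end{lemma}

\begin{proof}
Let $V\subset N$ be a coordinate ball so small that the closures of $V$ and of $U=K(V)$ lie in coordinate charts. We work in these coordinates. Since $H:U\to V$ is a homeomorphism of connected open sets, its local degree is constant, and so $\det DH$ does not change sign on $U$. Hence the area formula gives $\int_V\Omega=\pm\int_UH^*\Omega$ for every continuous compactly supported form $\Omega$ of top degree.

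For $\varphi\in C_c^\infty(V)$ let $\zeta=\varphi\,\iota_{\partial_j}dy$, where $dy$ is the coordinate volume form. Then $d\zeta=\partial_j\varphi\,dy$, and $H^*\zeta$ is a smooth form with compact support in $U$. Since $K_i\circ H=x_i$, Stokes' formula gives
$$
\Big|\int_VK_i\,\partial_j\varphi\,dy\Big|=\Big|\int_Ux_i\;d(H^*\zeta)\Big|=\Big|\int_Udx_i\wedge H^*\zeta\Big|\le C\|\varphi\|_\infty .
$$
Thus $K$ has bounded variation in $V$. As $K$ is also bounded, on compact subsets of $V$ we have, for small $h$,
$$
\|K(\cdot+h)-K\|_{L^2}^2\le2\,\|K\|_\infty\,\|K(\cdot+h)-K\|_{L^1}\le C|h| .
$$
This implies that $K$ is locally in $W^t$ for every $t<1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{stiff} and Corollary \ref{surfaces}}
Let $\beta$ be the given action, and let $H:M\to N$ be a conjugacy between a $C^\infty$ action $\alpha$ and $\beta$. The homeomorphism $H$ identifies the stationary measures of the two actions, and also their invariant measures. Hence $\alpha$ is stiff as well. Applying Theorem \ref{noncontraction} to both actions, we obtain
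$$
\lambda(\alpha)\ge0,\qquad\lambda^*(\alpha)\ge0,\qquad\lambda^J(\alpha)\ge0,\qquad\lambda^J(\beta)\ge0 .
$$
Since $\lambda(\beta)>0$, Corollary \ref{criterion} shows that $H$ is a $C^\infty$ map.

By Lemma \ref{BV}, the continuous equivariant map $H^{-1}:N\to M$ is in $W^{1/4}$. We apply Theorem \ref{regularity} to it, with the roles of $\alpha$ and $\beta$ exchanged. Since $\lambda^*(\beta)>0$, we have
$$
2\lambda(\alpha)+2t\,\lambda^*(\beta)+\lambda^J(\beta)>0\qquad\text{for all }t\ge1/4 .
$$
Hence $H^{-1}$ is $C^\infty$, and Theorem \ref{stiff} is proved.

For an area preserving action on a surface, the area form identifies covectors with vectors equivariantly, up to sign. So expansion on average implies coexpansion. The action is stiff by Theorem \ref{BQ}(iii), and Corollary \ref{surfaces} follows. \qed

\subsection{Proof of Theorem \ref{pairs}}
Let $c>0$ be smaller than $\lambda(\alpha_0)$ and $\lambda(\beta_0)$. We recall that $\lambda^J(\alpha_0)=\lambda^J(\beta_0)=0$. The numbers $\ell_n$ for the three bundles depend continuously on the action in the $C^1$ topology. So by \eqref{exponent}, the numbers $\lambda$, $\lambda^*$, and $\lambda^J$ are lower semicontinuous. Hence all actions close enough to $\alpha_0$ or to $\beta_0$ satisfy
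$$
\lambda>c,\qquad\lambda^*>0,\qquad\lambda^J>-c .
$$
Corollary \ref{criterion} then applies to continuous equivariant maps in both directions. \qed

\subsection{Proof of Theorems \ref{tori} and \ref{homog}}
It suffices to prove conjugacy rigidity for a subgroup of finite index, which is again finitely generated and satisfies the same hypotheses. For such a subgroup we take any symmetric finitely supported $\mu$ whose support generates it, and we verify the assumptions of Theorem \ref{stiff}.

In Theorem \ref{tori} we may assume that $\Gamma\subset SL(d,\Z)$. The action is stiff by Theorem \ref{BQ}(i). A finite group preserves a finite union of lines, so $\Gamma$ is infinite. Being discrete, it is unbounded. The dual representation is also unbounded and strongly irreducible. By Theorem \ref{furst}, the action on $\T^d$ is expanding and coexpanding on average. This proves Theorem \ref{tori}.

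In Theorem \ref{homog} we may assume that the Zariski closure $\mathbf S$ of the image of $\Gamma$ in $GL(\g)$ is Zariski connected. Right invariant vector fields identify the tangent bundle of $G/\Lambda$ with $G/\Lambda\times\g$. Under this identification the derivative of the action is the given representation on $\g$.

Since $\mathbf S$ is semisimple and Zariski connected, $\g$ is a direct sum of strongly irreducible subspaces, and $\Gamma$ acts on each of them with determinant $1$. If its image on some summand were bounded, then $\mathbf S$ would act there through a compact group, and hence trivially. This is excluded by the assumption on finite orbits. Thus Theorem \ref{furst} applies to each summand. Every unit vector has a component whose norm is bounded away from zero, so the action is expanding on average. The same argument for $\g^*$ gives coexpansion.

In case (a) stiffness is Theorem \ref{BQ}(ii). In case (b), $\mathbf S$ is a semisimple $\Q$-group of automorphisms of $G$. The stabilizer $S_\Lambda$ of $\Lambda$ in $\mathbf S(\R)$ is an arithmetic subgroup containing $\Gamma$, and it is a lattice by the theorem of Borel and Harish-Chandra. Hence $\Lambda'=S_\Lambda\ltimes\Lambda$ is a lattice in $G'=\mathbf S(\R)\ltimes G$. The nilmanifold $G/\Lambda$ embeds in $G'/\Lambda'$ as the $G$-orbit of the identity coset, and on this orbit left translations by $\Gamma$ act by the given automorphisms. The Zariski closure of $\Ad\Gamma$ on the Lie algebra of $G'$ is the image of $\mathbf S$. So Theorem \ref{BQ}(ii) applies to $G'/\Lambda'$, and the action on $G/\Lambda$ is stiff. This completes the proof of Theorem \ref{homog}. \qed

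\begin{thebibliography}{BRHW}

\bibitem[BQ1]{BQ1} Y. Benoist, J.-F. Quint. \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes.} Ann. of Math. 174 (2011).

\bibitem[BQ2]{BQ2} Y. Benoist, J.-F. Quint. \emph{Stationary measures and invariant subsets of homogeneous spaces (II).} J. Amer. Math. Soc. 26 (2013).

\bibitem[BQ3]{BQ3} Y. Benoist, J.-F. Quint. \emph{Random walks on reductive groups.} Springer, 2016.

\bibitem[BRH]{BRH} A. Brown, F. Rodriguez Hertz. \emph{Measure rigidity for random dynamics on surfaces and related skew products.} J. Amer. Math. Soc. 30 (2017).

\bibitem[BRHW]{BRHW} A. Brown, F. Rodriguez Hertz, Z. Wang. \emph{Global smooth and topological rigidity of hyperbolic lattice actions.} Ann. of Math. 186 (2017).

\bibitem[Ca]{Ca} E. Cawley. \emph{The Teichm\"uller space of the standard action of $SL(2,\Z)$ on $T^2$ is trivial.} Internat. Math. Res. Notices (1992).

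\bibitem[Ch]{Ch} P. N. Chung. \emph{Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces.} Preprint, 2020.

\bibitem[DD]{DD} J. DeWitt, D. Dolgopyat. \emph{Conservative coexpanding on average diffeomorphisms.} Preprint, 2025.

\bibitem[FJ]{FJ} F. T. Farrell, L. E. Jones. \emph{Anosov diffeomorphisms constructed from $\pi_1\mathrm{Diff}(S^n)$.} Topology 17 (1978).

\bibitem[FKS]{FKS} D. Fisher, B. Kalinin, R. Spatzier. \emph{Global rigidity of higher rank Anosov actions on tori and nilmanifolds.} J. Amer. Math. Soc. 26 (2013).

\bibitem[Fu]{Fu} H. Furstenberg. \emph{Noncommuting random products.} Trans. Amer. Math. Soc. 108 (1963).

\bibitem[FK]{FK} H. Furstenberg, Y. Kifer. \emph{Random matrix products and measures on projective spaces.} Israel J. Math. 46 (1983).

\bibitem[GHS]{GHS} A. Gorodnik, T. Hitchman, R. Spatzier. \emph{Regularity of conjugacies of algebraic actions of Zariski-dense groups.} Ergodic Theory Dynam. Systems 35 (2015).

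\bibitem[HKO]{HKO} S. Hencl, P. Koskela, J. Onninen. \emph{Homeomorphisms of bounded variation.} Arch. Ration. Mech. Anal. 186 (2007).

\bibitem[H\"o]{Ho} L. H\"ormander. \emph{The analysis of linear partial differential operators III.} Springer, 1985.

\bibitem[KS]{KS} B. Kalinin, V. Sadovskaya. \emph{Periodic data rigidity for cocycles and hyperbolic automorphisms.} arXiv:2604.13401.

\bibitem[KSW1]{KSW1} B. Kalinin, V. Sadovskaya, Z. J. Wang. \emph{Smooth local rigidity for hyperbolic toral automorphisms.} Comm. Amer. Math. Soc. 3 (2023).

\bibitem[KSW2]{KSW2} B. Kalinin, V. Sadovskaya, Z. J. Wang. \emph{Global smooth rigidity for toral automorphisms.} arXiv:2407.13877.

\bibitem[L]{L} R. de la Llave. \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems.} Comm. Math. Phys. 150 (1992).

\bibitem[Me]{Me} Y. Meyer. \emph{Remarques sur un th\'eor\`eme de J.-M. Bony.} Rend. Circ. Mat. Palermo (2), suppl. 1 (1981).

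\bibitem[RHW]{RHW} F. Rodriguez Hertz, Z. Wang. \emph{Global rigidity of higher rank abelian Anosov algebraic actions.} Invent. Math. 198 (2014).

\bibitem[Sh]{Sh} M. Shubin. \emph{Pseudodifferential operators and spectral theory.} Second edition, Springer, 2001.

\bibitem[W]{W} Z. J. Wang. \emph{Global periodic-data rigidity for irreducible toral automorphisms.} arXiv:2606.29603.

\end{thebibliography}

\end{document}
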